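# Contraction semigroups on commutative and noncommutative $L^p$-spaces: $H^\infty$ calculus without dilations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the negative generator of every contraction semigroup on a classical $L^p$-space, $1<p<\infty$, has a bounded $H^\infty$ functional calculus of angle at most $\pi/2$. No positivity is assumed. The same holds on every noncommutative $L^p$-space for positive contraction semigroups, completely contractive semigroups and diffusion semigroups. This answers the main open question of Junge, Le Merdy and Xu. The angle $\pi/2$ is optimal even for analytic semigroups: for each $p\ne2$ we construct a bounded analytic semigroup on $L^p[0,1]$ that is contractive for real times but fails maximal regularity.

## 1. Introduction

All spaces are complex, $1<p<\infty$, $p'=p/(p-1)$, and $\Sigma_\theta=\{\lambda\neq0:|\arg\lambda|<\theta\}$. If $T_t=e^{-tA}$ is a bounded $C_0$-semigroup, then $A$ is sectorial of angle $\omega(A)\le\pi/2$. For $\theta>\omega(A)$, a Cauchy integral defines $f(A)$ for $f\in H_0^\infty(\Sigma_\theta)$, the bounded holomorphic functions with power decay at $0$ and $\infty$. The operator $A$ has a *bounded $H^\infty(\Sigma_\theta)$ calculus* if $\|f(A)\|\le C\|f\|_\infty$ for these $f$. We write $\omega_H(A)$ for the infimum of such $\theta$, and $\omega_R(A)$ for the angle of R-sectoriality. See [HNVW] for these notions and [PX] for noncommutative $L^p$-spaces.

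### Previous results

**Classical $L^p$.** Contraction semigroups on Hilbert space satisfy $\omega_H(A)\le\pi/2$, by von Neumann's inequality. On $L^p$ the same is known for positive, or more generally contractively regular, contraction semigroups. This is due to Cowling [Co], Duong, and Hieber–Prüss [HP], and rests on Coifman–Weiss transference and Akcoglu's dilation theorem [AS, Fe]. Weis [We] showed that a positive contraction semigroup which is bounded analytic has maximal regularity.

The question for arbitrary contraction semigroups on $L^p$ is Problem 3 in Fackler's survey [Fa]. As recalled there, Le Merdy observed that a positive answer would follow from Matsaev's conjecture, but Drury disproved that conjecture for $p=4$. A related problem asks whether $\omega(A)<\omega_H(A)<\pi$ can occur on $L^p$ ([HNVW, Problem P.13]; see also [Fa, Problem 1]). Examples were known on subspaces of $L^p$ [KLW].

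**Noncommutative $L^p$.** A *diffusion semigroup* on a semifinite von Neumann algebra $M$ is a weak\*-continuous semigroup of normal contractions that are selfadjoint with respect to the trace. It acts contractively on every $L^p(M)$. Junge, Le Merdy and Xu [JLX] asked whether its generator always has a bounded $H^\infty$ calculus, and called this "the most interesting general question".

That work motivated Junge and Le Merdy [JL] to look for a noncommutative Akcoglu dilation theorem. They proved that it fails, even for completely positive contractions. Positive answers have been obtained for classes of semigroups that do have dilations; see [JLX], [Ar], and the dilation of symmetric Markov semigroups announced by Junge, Ricard and Shlyakhtenko. For general positive contractions on a single $L^p(M)$, a Schur test [CLR] and a maximal ergodic theorem [ME] were obtained very recently.

### New results

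An operator $T$ on $L^p(M)$ is *2-contractive* if $\mathrm{id}\otimes T$ is a contraction on $L^p(M_2(M))$. Complete contractions have this property.

**Theorem A.** *Let $M$ be a von Neumann algebra and $T_t=e^{-tA}$ a $C_0$-semigroup of contractions on $L^p(M)$. Assume any one of the following:*

- *(a) $M$ is commutative;*
- *(b) $p$ or $p'$ is an even integer;*
- *(c) each $T_t$ is 2-contractive;*
- *(d) each $T_t$ is positive;*
- *(e) $M$ is semifinite and each $T_t$ is contractive for every $L^r$-norm, $1<r<\infty$.*

*Then for $\pi/2<\theta<\pi$,*
$$\|f(A)\|\le C_{p,\theta}\|f\|_\infty,\qquad f\in H_0^\infty(\Sigma_\theta),$$
*where the constant depends only on $p$ and $\theta$.*

**Corollary B.**

1. *Every noncommutative diffusion semigroup satisfies $\omega_H(A)\le\pi|\frac1p-\frac12|$ on $L^p(M)$.*
2. *If an analytic semigroup on a classical $L^p$-space is contractive on $\Sigma_\delta$, where $0<\delta\le\pi/2$, then $\omega_H(A)\le\pi/2-\delta$ and $A$ has maximal regularity.*
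3. *In the setting of Theorem A, let $0<\alpha<1$. There are a $C_0$-group of isometries $(U_t)$ on a noncommutative $L^p$-space and bounded operators $J,Q$ such that $e^{-tA^\alpha}=QU_tJ$ for $t\ge0$. For diffusion semigroups one may take $\alpha=1$.*

Thus an isomorphic form of Akcoglu's theorem survives the counterexample of [JL].

**Theorem C.** *For every $p\ne2$ there is a contraction semigroup $e^{-tA}$ on $L^p[0,1]$, with $A$ invertible, such that*
$$\omega(A)=0,\qquad \omega_R(A)=\omega_H(A)=\pi/2.$$
*In particular, the semigroup is bounded analytic of angle $\pi/2$ but fails maximal regularity.*

Theorems A and C settle all parts of [Fa, Problem 3]. The answer is yes for the $H^\infty$ calculus and bounded imaginary powers, and no for R-analyticity, even assuming analyticity. Theorem C also settles the angle problem on $L^p$. We do not decide whether Theorem A holds when none of (a)–(e) is assumed.

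### The method

We write $\|a\|_p^p$, up to constants, as an energy $\mathcal E(a;a)$. The first argument supplies a weight and the second is differentiated. The functional calculus is easy to control in the second argument.

Given $y=f(A)x$, we replace the weight $y$ by the weights $z_j=y+jLx$, with $L$ large. Since $y=g_j(A)z_j$ with $\|g_j\|_\infty=O(1/L)$, this gains a factor $L^{-2}$, and the unknown norm $\|y\|_p$ can be absorbed.

Differentiating a convex functional along a semigroup is an idea from Stein's Littlewood–Paley theory, used also in [CD] and, with Bregman divergences, in [BBL]. The change of weight is the new step.

## 2. Reductions

Fix $\theta\in(\pi/2,\pi)$. Constants implicit in $\lesssim$ and $\approx$ depend only on $p$ and $\theta$.

Let $T$ be a contraction, $0\le\rho<1$ and $f\in H^\infty(\Sigma_\theta)$. Since $\Sigma_\theta$ contains the disc $|\lambda-1|<1$, we have
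$$f(I-\rho T)=\sum_{n\ge0}c_n\rho^nT^n,\qquad |c_n|\le\|f\|_\infty,\tag{1}$$
where $f(1-\zeta)=\sum c_n\zeta^n$. We prove the following discrete statement.

**Theorem A′.** *If a contraction $T$ on $L^p(M)$ satisfies one of (a)–(e), then $\|f(I-\rho T)\|\lesssim\|f\|_\infty$ for all such $\rho$ and $f$.*

**Theorem A′ implies Theorem A.** The operator
$$R_\varepsilon=(I+\varepsilon A)^{-1}=\int_0^\infty e^{-t}T_{\varepsilon t}\,dt$$
inherits the hypothesis on the semigroup. Put
$$A_\varepsilon=\varepsilon I+AR_\varepsilon=(\varepsilon+\varepsilon^{-1})\bigl(I-(1+\varepsilon^2)^{-1}R_\varepsilon\bigr).$$
Sectors are invariant under dilations, so Theorem A′ gives $\|f(A_\varepsilon)\|\lesssim\|f\|_\infty$.

As $\varepsilon\to0$, we have $A_\varepsilon x\to Ax$ on the domain of $A$. Also $\|(\lambda-A_\varepsilon)^{-1}\|\le|\operatorname{Re}\lambda|^{-1}$ for $\operatorname{Re}\lambda<0$. Hence these resolvents converge strongly to those of $A$. By dominated convergence, $f(A_\varepsilon)\to f(A)$ strongly for $f\in H_0^\infty(\Sigma_\theta)$.

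**We may assume $p>2$.** Each hypothesis passes to the adjoint $T^*$ on $L^{p'}(M)$, taken for the bilinear trace pairing. The case $p=2$ is von Neumann's inequality.

**We may assume that $M$ has a normal faithful finite trace $\tau$.** There is a net of algebras $M_i$ with such traces, together with completely positive complete contractions
$$\alpha_i:L^p(M)\to L^p(M_i),\qquad \beta_i:L^p(M_i)\to L^p(M),$$
such that $\beta_i\alpha_i\to I$ strongly. For semifinite $M$, use corners of finite trace. In general, pass to $\sigma$-finite corners and use the inclusions and conditional expectations of Haagerup's reduction theorem [HJX, Theorems 2.1 and 3.1].

The operators $T_i=\alpha_iT\beta_i$ inherit the hypothesis on $T$, and $\beta_iT_i^n\alpha_i\to T^n$ strongly. By (1), a uniform estimate for the $T_i$ gives the estimate for $T$.

Both assumptions are in force in Sections 3–6.

## 3. The Bregman divergence of the $L^p$-norm

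The function $\Phi(a)=\frac1p\|a\|_p^p$ is convex and continuously differentiable over $\mathbb R$. Set
$$\Delta(a;h)=\Phi(a+h)-\Phi(a)-\Phi'(a)h\ \ge0.$$
Write
$$s=\frac p2-1=m+\sigma,\qquad m\in\{0,1,2,\dots\},\quad 0\le\sigma<1,$$
and define
$$N_a(h)^2=\|h|a|^s\|_2^2+\||a^*|^sh\|_2^2,\qquad E(a;h)=N_a(h)^2+\|h\|_p^p.$$
By Hölder's inequality, $N_a$ is a continuous seminorm on $L^p(M)$. Zeroth powers always mean $1$.

**Lemma 1.** $\Delta(a;h)\approx E(a;h)$ *for all $a,h\in L^p(M)$.*

For commutative $M$ this is an elementary pointwise inequality. In general we use the inequality of Birman–Koplienko–Solomyak, Ando and Kosaki (see [Ri, Section 2]):
$$\|x^\sigma-y^\sigma\|_{r/\sigma}\le\|x-y\|_r^\sigma\qquad(x,y\ge0,\ 0<\sigma<1,\ r\ge1).\tag{2}$$

*Proof.* Replace each $x\in\{a,h\}$ by $\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$. This doubles both sides, so we may assume that $a,h$ are selfadjoint. By continuity we may also assume that they are bounded. Put $b=a+h$.

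Left multiplication by $a$ and right multiplication by $b$ commute on $L^2(M)$. Let $\nu$ be their joint spectral measure at the vector $1$, as in the usual proof of Klein's inequality. Then $\tau(F(a)G(b))=\int F(\xi)G(\eta)\,d\nu$, so Taylor's formula gives
$$\Delta(a;h)=(p-1)\int(\eta-\xi)^2\int_0^1(1-t)|\xi+t(\eta-\xi)|^{2s}\,dt\,d\nu(\xi,\eta).$$
By homogeneity and compactness, the inner integral is comparable to $|\xi|^{2s}+|\eta|^{2s}$. Expanding the square and using the trace property gives
$$\int|\xi|^{2s}(\eta-\xi)^2d\nu=\tau(|a|^{2s}h^2),$$
and similarly with $\eta$ and $b$. Thus
$$\Delta(a;h)\approx\||a|^sh\|_2^2+\||b|^sh\|_2^2.\tag{3}$$

Clarkson's inequality says that $\Phi(a+h/2)+\Phi(h/2)\le\frac12(\Phi(a)+\Phi(b))$. Since $\Phi(a+h/2)\ge\Phi(a)+\frac12\Phi'(a)h$, we obtain
$$\|h\|_p^p\le p2^{p-1}\Delta(a;h).\tag{4}$$
Together, (3) and (4) prove $E\lesssim\Delta$.

For the converse, by (3) and homogeneity it suffices to prove $\||b|^sh\|_2\lesssim1$ when $\|h\|_p\le1$ and $\||a|^sh\|_2\le1$. Apply the three lines theorem to $\zeta\mapsto(|a|+\varepsilon)^{s\zeta}h$ and let $\varepsilon\to0$. This gives
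$$\||a|^th\|_{p/(1+t)}\le1,\qquad0\le t\le s.$$
The element $c=b^mh$ is a sum of $2^m$ words $a^{j_1}h\cdots a^{j_l}h$ with $\sum(j_i+1)=m+1$. By Hölder's inequality,
$$\|c\|_{p/(m+1)}\le2^m,\qquad\||a|^\sigma c\|_2\le2^m.$$
Since $\||b|^sh\|_2=\||b|^\sigma c\|_2$, we are done if $\sigma=0$.

If $\sigma>0$, then $b^2\le2(a^2+h^2)$ and operator monotonicity give
$$|b|^{2\sigma}\le2^\sigma(|a|^{2\sigma}+d),\qquad d=(a^2+h^2)^\sigma-|a|^{2\sigma}.$$
By (2), $\|d\|_{p/(2\sigma)}\le1$. As $2\sigma+2(m+1)=p$, we conclude that
$$\||b|^\sigma c\|_2^2\le2^\sigma\bigl(\||a|^\sigma c\|_2^2+\|d\|_{p/(2\sigma)}\|c\|_{p/(m+1)}^2\bigr)\lesssim1.\qquad\blacksquare$$

## 4. Two energy estimates

In this section $T$ is any contraction on $L^p(M)$, and $A=I-\rho T$. The spectrum of $A$ is a compact subset of the open right half-plane. The operators $e^{-tA}$ and $(I+tA)^{-1}$ are contractions for $t\ge0$. Put
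$$B=A^{1/2},\qquad P_u=e^{-uB},\qquad G_t=I-(I+tA)^{-1},\qquad d\mu(t)=t^{-3/2}dt.$$
The corresponding scalar identities and the Riesz–Dunford calculus give
$$\int_0^\infty(I-e^{-tA})\,d\mu=2\sqrt\pi\,B,\qquad\int_0^\infty G_t\,d\mu=\pi B,\qquad\int_0^\infty G_t^2\,d\mu=\frac\pi2B.\tag{5}$$
Define
$$\mathcal E(a;b)=\int_0^\infty\!\!\int_0^\infty E(P_ua;\,G_tP_ub)\,d\mu(t)\,du.$$

**Proposition 2.** *For $a\in L^p(M)$ and $g\in H^\infty(\Sigma_\theta)$ with $\|g\|_\infty\le1$,*
$$\|a\|_p^p\lesssim\mathcal E(a;a),\tag{6}$$
$$\mathcal E(a;g(A)a)\lesssim\|g\|_\infty^2\,\|a\|_p^p.\tag{7}$$

*Proof.* Let $D(a)=\Phi'(a)Ba$. Since $\frac d{du}\Phi(P_ua)=-D(P_ua)$ and $P_u\to0$, we have
$$\Phi(a)=\int_0^\infty D(P_ua)\,du.\tag{8}$$

**Proof of (6).** For any contraction $S$, convexity gives
$$\Phi(a-h)\ge\Phi(Sa-Sh)\ge\Phi(a)+\Phi'(a)(Sa-Sh-a).$$
Equivalently,
$$\Phi'(a)(I-S)h\le\Delta(a;-h)+\Phi'(a)(I-S)a.$$
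Take $S=(I+tA)^{-1}$ and $h=4G_ta$, and integrate using (5):
$$2\pi D(a)\le\int_0^\infty\Delta(a;-4G_ta)\,d\mu(t)+\pi D(a).$$
By Lemma 1, $D(a)\lesssim\int E(a;G_ta)\,d\mu(t)$. Apply this to $P_ua$ and use (8).

**Proof of (7).** For any contraction $S$,
$$\Delta(a;Sa-a)=\Phi(Sa)-\Phi(a)+\Phi'(a)(I-S)a\le\Phi'(a)(I-S)a.$$
Taking $S=e^{-tA}$ and using Lemma 1 and (5), we obtain
$$\int_0^\infty E\bigl(a;(I-e^{-tA})a\bigr)\,d\mu(t)\lesssim D(a).\tag{9}$$

We next express $G_tg(A)$ through the operators $I-e^{-rA}$. Let $\Gamma=\partial\Sigma_\omega$, where $\omega=\frac12(\theta+\frac\pi2)$. Cauchy's formula gives
$$G_tg(A)=\frac1{2\pi i}\int_\Gamma\frac{t\,g(\lambda)}{1+t\lambda}\,A(\lambda-A)^{-1}d\lambda.$$
For $\operatorname{Re}\lambda<0$,
$$A(\lambda-A)^{-1}=\lambda\int_0^\infty e^{\lambda r}(I-e^{-rA})\,dr.$$
Consequently
$$G_tg(A)=\int_0^\infty K(t,r)(I-e^{-rA})\frac{dr}r,\qquad K(t,r)=\frac r{2\pi i}\int_\Gamma\frac{t\lambda\,g(\lambda)}{1+t\lambda}e^{\lambda r}d\lambda.$$
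On $\Gamma$ we have $|t\lambda/(1+t\lambda)|\lesssim\min(1,t|\lambda|)$ and $|e^{\lambda r}|=e^{-r|\lambda||\cos\omega|}$. Hence
$$|K(t,r)|\lesssim\|g\|_\infty\min(1,t/r).$$
These bounds and $\|I-e^{-rA}\|\le2\min(1,r)$ also justify the use of Fubini's theorem.

Let $N$ be a continuous seminorm, and put $\psi(r)=N((I-e^{-rA})a)$. Substituting $r=tv$ gives
$$N(G_tg(A)a)\lesssim\|g\|_\infty\int_0^\infty\min(1,v^{-1})\,\psi(tv)\frac{dv}v.$$
For $\gamma\in\{2,p\}$ we have $\|\psi(\cdot\,v)\|_{L^\gamma(\mu)}=v^{1/(2\gamma)}\|\psi\|_{L^\gamma(\mu)}$. Since $0<1/(2\gamma)<1$, Minkowski's inequality yields
$$\int_0^\infty N(G_tg(A)a)^\gamma d\mu(t)\lesssim\|g\|_\infty^\gamma\int_0^\infty\psi^\gamma d\mu,$$
with a constant independent of $N$. Use this with $(N,\gamma)=(N_a,2)$ and $(\|\cdot\|_p,p)$. By (9) and $\|g\|_\infty^p\le\|g\|_\infty^2$,
$$\int_0^\infty E(a;G_tg(A)a)\,d\mu(t)\lesssim\|g\|_\infty^2D(a).$$
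Apply this to $P_ua$ and use (8). $\blacksquare$

## 5. Changing the weight: cases (a), (b) and (c)

Let $n=m+2$, and let $e_{ij}$ be the matrix units of $M_2$.

**Lemma 3.** *Let $y,w,h,h_1,\dots,h_n\in L^p(M)$, and put $z_j=y+jw$.*

*(i) If $M$ is commutative or $p$ is an even integer, then*
$$E(y;h)\lesssim\sum_{j=1}^nE(z_j;h).$$

*(ii) For every $M$ and every $p>2$,*
$$E(y;h)\lesssim\sum_{j,k=1}^n\ \sum_{e\in\{e_{12},e_{21}\}}E\bigl(e_{11}\otimes z_j+k\,e\otimes y;\ e_{11}\otimes h+k\,e\otimes h_j\bigr),$$
*where the right side is computed in $L^p(M_2(M))$.*

*Proof.* The term $\|h\|_p^p$ is dominated by each summand. By taking adjoints, it therefore suffices to estimate $\|h|y|^s\|_2$. In the commutative case, (i) follows from $|y|\le2|z_1|+|z_2|$.

In general we use the following fact. A vector-valued polynomial $F$ of degree less than $n$ in a real variable has vanishing $n$-th difference, so
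$$\|F(0)\|\le2^n\sum_{j=1}^n\|F(j)\|.\tag{10}$$
Let $W(a)=a^*aa^*\cdots$ be the alternating product with $m$ factors. Put $[a]=a^*a$ if $m$ is even, and $[a]=aa^*$ if $m$ is odd. Then $W(a)[a]^\sigma W(a)^*=|a|^{2s}$, and so
$$\|h|a|^s\|_2=\|hW(a)[a]^{\sigma/2}\|_2.\tag{11}$$
Fix $d=[y]^{\sigma/2}$. Applying (10) to $j\mapsto hW(y+jw)d$ gives
$$\|h|y|^s\|_2\lesssim\sum_{j=1}^n\|hW(z_j)d\|_2.\tag{12}$$
If $p$ is an even integer, then $\sigma=0$ and $d=1$, and (i) follows from (11).

For (ii), fix $j$. Choose $e=e_{21}$ if $m$ is even and $e=e_{12}$ if $m$ is odd. Put
$$Z_k=e_{11}\otimes z_j+k\,e\otimes y,\qquad H_k=e_{11}\otimes h+k\,e\otimes h_j.$$
For $k\ge1$,
$$[Z_k]=e_{11}\otimes([z_j]+k^2[y])\ge e_{11}\otimes[y].$$
By operator monotonicity, $(e_{11}\otimes d)^2\le[Z_k]^\sigma$. Hence, by (11),
$$\|H_kW(Z_k)(e_{11}\otimes d)\|_2\le\|H_k|Z_k|^s\|_2.$$
The expression inside the left norm is a polynomial in $k$ of degree at most $m+1<n$. Its value at $k=0$ is $e_{11}\otimes hW(z_j)d$. Now (10) and (12) give (ii). $\blacksquare$

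**Proof of Theorem A′ in cases (a) and (b).** Let $A=I-\rho T$, $\|f\|_\infty\le1$, $x\in L^p(M)$ and $y=f(A)x$. For $L\ge2$ and $1\le j\le n$, put
$$z_j=y+jLx,\qquad g_j=\frac f{f+jL}.$$
Then $\|g_j\|_\infty\le2/L$ and $g_j(A)z_j=y$.

Apply Lemma 3(i) under the integral defining $\mathcal E$, with $(y,w,h)$ replaced by $(P_uy,\,LP_ux,\,G_tP_uy)$. Together with Proposition 2, this gives
$$\|y\|_p^p\lesssim\mathcal E(y;y)\lesssim\sum_j\mathcal E(z_j;g_j(A)z_j)\lesssim L^{-2}\sum_j\|z_j\|_p^p.$$
Thus
$$\|y\|_p^p\le C\bigl(L^{-2}\|y\|_p^p+L^{p-2}\|x\|_p^p\bigr),\tag{13}$$
where $C=C(p,\theta)$ does not depend on $L$. Choosing $L\ge2$ with $L^2\ge2C$ gives $\|y\|_p\lesssim\|x\|_p$. $\blacksquare$

**Case (c).** Keep the same notation. Proposition 2 now also applies to $\tilde A=\mathrm{id}\otimes A$ on $L^p(M_2(M))$. Denote its energy by $\tilde{\mathcal E}$. For $Z_{jke}=e_{11}\otimes z_j+k\,e\otimes y$ we have
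$$g_j(\tilde A)Z_{jke}=e_{11}\otimes y+k\,e\otimes g_j(A)y.$$
Use Lemma 3(ii) under the integral, with the previous substitutions and $h_j=G_tP_ug_j(A)y$. We obtain
$$\|y\|_p^p\lesssim\mathcal E(y;y)\lesssim\sum_{j,k,e}\tilde{\mathcal E}\bigl(Z_{jke};g_j(\tilde A)Z_{jke}\bigr)\lesssim L^{-2}\sum_{j,k,e}\|Z_{jke}\|_p^p.$$
This gives (13) again. $\blacksquare$

## 6. Interpolation: cases (d) and (e)

Let $k$ be the least even integer greater than $p$. In case (e), the operator $f(I-\rho T)$ has norm $\lesssim\|f\|_\infty$ on $L^2(M)$ and $L^k(M)$, by (b). Interpolation gives the result on $L^p(M)$.

For (d), we place $T$ in an analytic family of contractions on varying $L^r$-spaces. The members of this family need not be positive, so it is essential that (b) covers arbitrary contractions.

The following Schur test, and its use to build such a family, are due to Coine, Laforge and Ricard [CLR], extending work of Pisier. We include a different proof for completeness.

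**Lemma 4.** *Let $T$ be positive on $L^p(M)$ with $\|T\|<1$. There are $v,w\in L^p(M)_+$, with bounded inverses, such that*
$$Tv\le w,\qquad T^*(w^{p-1})\le v^{p-1}.\tag{14}$$

*Proof.* Write $q=p'$. For selfadjoint $v\in L^p$ and $u\in L^q$, Young's inequality gives
$$F_0(v,u):=\tfrac1p\|v\|_p^p+\tfrac1q\|u\|_q^q-\tau(uTv)\ge(1-\|T\|)\bigl(\tfrac1p\|v\|_p^p+\tfrac1q\|u\|_q^q\bigr).$$
On the complete metric space $L^1_+\times L^1_+$, define $F(v,u)=F_0(v,u)-\tau(v)-\tau(u)$, with value $+\infty$ outside $L^p\times L^q$. Then $F$ is bounded below, and its sublevel sets are bounded in $L^p\times L^q$.

We check that $F$ is lower semicontinuous. Suppose that $(v+a_i,u+b_i)$ is a sequence in a sublevel set, with $a_i,b_i\to0$ in $L^1$. Then $(v,u)\in L^p\times L^q$, and $(a_i,b_i)\to0$ weakly in that space. Let $e_i$ be the spectral projection of $|a_i|$ for $(\|a_i\|_1^{1/2},\infty)$. We have $\tau(e_i)\to0$ and $\|a_ie_i^\perp\|_\infty\to0$. Projection onto the block diagonal is contractive, so
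$$\|v+a_i\|_p^p\ge\|e_i(v+a_i)e_i\|_p^p+\|e_i^\perp(v+a_i)e_i^\perp\|_p^p=\|a_i\|_p^p+\|v\|_p^p+o(1).$$
The same argument applies to $u+b_i$. Therefore
$$F(v+a_i,u+b_i)\ge F(v,u)+F_0(a_i,b_i)+o(1)\ge F(v,u)+o(1).$$

Ekeland's variational principle now gives a point $(v,u)$ with $F(v,u)<\infty$ and
$$F(v',u')\ge F(v,u)-\tfrac12\bigl(\|v'-v\|_1+\|u'-u\|_1\bigr)$$
for all $v',u'\in L^1_+$. Perturb each variable by $th$, with $h\in M_+$, and let $t\downarrow0$. This yields
$$v^{p-1}\ge T^*u+\tfrac12,\qquad u^{q-1}\ge Tv+\tfrac12.$$
Take $w=u^{q-1}$. $\blacksquare$

**Proof of Theorem A′ in case (d).** Since $\rho T=\sqrt\rho\,(\sqrt\rho\,T)$, we may assume $\|T\|<1$. Choose $v,w$ as in Lemma 4.

Put $e_l=1_{[0,l]}(v)$ and $e_l'=1_{[0,l]}(w)$. The positive contractions $x\mapsto e_l'T(e_lxe_l)e_l'$ converge strongly to $T$. They satisfy (14) with $\min(v,l)$ and $\min(w,l)$ in place of $v$ and $w$. By (1), we may thus assume that $v,w$ are bounded and invertible.

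For $z\in\mathbb C$, define
$$S_z(x)=w^\alpha\,T(v^{-\alpha}xv^{-\alpha})\,w^\alpha,\qquad\alpha=\frac{pz-1}2.$$
Then $S_{1/p}=T$. The maps $S_0$ and $S_1^*$ are positive, and (14) says that $S_0(1)\le1$ and $S_1^*(1)\le1$. By the Russo–Dye theorem, both are contractions on $M$. So $S_1$ is contractive for the $L^1$-norm.

It follows that $T$ is bounded on every $L^r(M)$, $1\le r\le\infty$. On each of these spaces, $z\mapsto S_z$ is entire and bounded on vertical strips. An imaginary translation of $z$ only composes $S_z$ with left and right multiplications by unitaries. By Stein interpolation,
$$\|S_z:L^r(M)\to L^r(M)\|\le1\qquad\text{when }\operatorname{Re}z=1/r.$$

For $r\in\{2,k\}$ and $\operatorname{Re}z=1/r$, case (b) and (1) give
$$\Bigl\|\sum_{j=0}^Nc_j\rho^jS_z^j\Bigr\|_{L^r\to L^r}\le\Bigl(C_{k,\theta}+\frac{\rho^{N+1}}{1-\rho}\Bigr)\|f\|_\infty.$$
Stein interpolation gives the same bound on $L^p(M)$ at $z=1/p$. Let $N\to\infty$. This completes the proofs of Theorems A′ and A. $\blacksquare$

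## 7. Proof of Corollary B

All the spaces $L^p(M)$ are UMD. We use four known results for a bounded $C_0$-semigroup $e^{-tA}$ on such a space $X$. Injectivity of $A$ is immaterial, since $X=\ker A\oplus\overline{\operatorname{ran}A}$.

- **(F1)** If $A$ has a bounded $H^\infty$ calculus, then $\omega_H(A)=\omega_R(A)$ [KW, Section 5].
- **(F2)** For a bounded analytic semigroup, maximal regularity is equivalent to $\omega_R(A)<\pi/2$. It is also equivalent to R-boundedness of $\{e^{-zA}:z\in\Sigma_\delta\}$ for some $\delta>0$ [We, Theorem 4.2].
- **(F3)** If a diffusion semigroup satisfies $\omega_H\le\pi/2$ on $L^r(M)$ for every $1<r<\infty$, then it satisfies $\omega_H\le\pi|\frac1p-\frac12|$ on $L^p(M)$ [JLX, Proposition 5.8].
- **(F4)** If $\omega_H(A)<\pi/2$, then $e^{-tA}=QU_tJ$ for bounded $J,Q$ and a $C_0$-group of isometries $(U_t)$ on some $L^p(\Omega;X)$ ([AFL, Section 4], building on [FW]).

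Part 1 follows from Theorem A(e) and (F3).

For part 2, let $0<\beta<\delta$. Theorem A(a) and (F1) give $\omega_R(e^{\pm i\beta}A)\le\pi/2$. Hence $\omega_R(A)\le\pi/2-\beta$. Now apply Theorem A(a), (F1) and (F2) to $A$.

For part 3, the composition rule gives $\omega_H(A^\alpha)\le\alpha\pi/2$. Apply (F4), noting that $L^p(\Omega;L^p(M))=L^p(L^\infty(\Omega)\overline\otimes M)$. For diffusion semigroups, part 1 allows us to apply (F4) to $A$ itself. $\blacksquare$

## 8. Proof of Theorem C

The three angles are preserved by taking adjoints on $L^p$, so assume $p>2$ and put $q=p'$. Let $\mathbb E$ denote integration on $[0,1]$, viewed also as the projection onto the constants.

We first build contractions $\mathbb E+S$ in which $S$ is tiny on $L^p$ but is almost a shift on $L^2$. A tensor product then makes R-boundedness on $L^p$ detect the behaviour on $L^2$. Playing two norms against each other is also the idea of Kalton's examples (see [KLW]). The use of independent copies is in the spirit of Rosenthal's inequality.

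**Lemma 5.** *Let $n\ge2$, $\kappa>1$ and $\varepsilon>0$. There are real, mean-zero, orthonormal simple functions $h_1,\dots,h_n$ on $[0,1]$ such that*
$$Sg=\kappa^{-2}\sum_{k=1}^{n-1}\mathbb E(gh_{k+1})\,h_k$$
*satisfies $\|S\|_{p\to p}\le\varepsilon$ and $\|\mathbb E+S\|_{p\to p}\le1$.*

*Proof.* We may decrease $\varepsilon$. For $r\in\{p,q\}$ and $b\in\mathbb C$, set
$$\varphi_r(b)=\frac{|1+b|^r+|1-b|^r-2}{2r},\qquad Q_r(b)=\frac{(r-1)(\operatorname{Re}b)^2+(\operatorname{Im}b)^2}2.$$
Then $\varphi_r(b)=Q_r(b)+O(|b|^4)$ near $0$. Consequently, for some $C_1=C_1(p,\kappa)$,
$$\varphi_p(b)\le\kappa Q_p(b)+C_1|b|^p,\qquad b\in\mathbb C.\tag{15}$$

*Choice of the functions.* The ratio $\varphi_q/Q_q$ tends to $1$ at zero and to $0$ at infinity. So it is bounded by some $C_0$, and it is at most $\sqrt\kappa$ outside an annulus $\Lambda^{-1}\le|b|\le\Lambda$. Choose $N$ with $\sqrt\kappa+C_0/N\le\kappa$.

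For $t\ge1$ put $t_i=t(2\Lambda^2)^i$, $1\le i\le N$. Let $h$ take each value $\pm t_i$ on a set of measure $1/(2Nt_i^2)$, and vanish elsewhere. Then $\mathbb Eh=0$ and $\|h\|_2=1$. For each $b$, at most one of the points $bt_i$ lies in the annulus. Hence
$$\mathbb E\varphi_q(bh)=\frac1N\sum_{i=1}^N\frac{\varphi_q(bt_i)}{t_i^2}\le\kappa Q_q(b).\tag{16}$$
As $t\to\infty$, both $\|h\|_q$ and the measure of the support of $h$ tend to zero. We can therefore choose successively disjointly supported functions $h_1,\dots,h_n$ of this kind with
$$\sum_{k<n}\|h_k\|_p\|h_{k+1}\|_q\le\varepsilon.$$
This ensures $\|S\|_{p\to p}\le\varepsilon$. By symmetry and disjointness,
$$\frac1r\Bigl\|1+\sum_kb_kh_k\Bigr\|_r^r=\frac1r+\sum_k\mathbb E\varphi_r(b_kh_k).\tag{17}$$

*Contractivity.* Let $g\in L^p$ have mean zero. Put $c_k=\mathbb E(gh_k)$ and $\Delta=\Delta(1;g)=\Phi(1+g)-1/p$. Apply Young's inequality to $1+g$ and $1+\sum\overline{b_k}h_k$. By (16) and (17),
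$$\Delta\ge\sup_{(b_k)}\sum_k\bigl(\operatorname{Re}(c_k\overline{b_k})-\kappa Q_q(b_k)\bigr)=\kappa^{-1}\sum_kQ_p(c_k).$$
The equality uses $(p-1)(q-1)=1$. Now (17), (15) and (4) give
$$\Phi(1+Sg)-\frac1p\le\kappa^{-3}\sum_kQ_p(c_k)+C_1\|Sg\|_p^p\le\bigl(\kappa^{-2}+p2^{p-1}C_1\varepsilon^p\bigr)\Delta.$$
For small $\varepsilon$ this is at most $\Delta$, so $\|1+Sg\|_p\le\|1+g\|_p$. By homogeneity, $\mathbb E+S$ is contractive on functions with nonzero mean, and these are dense. $\blacksquare$

**Construction of the semigroup.** Let $S_n$ be given by Lemma 5 with $\kappa=1+1/n$ and $\varepsilon=1/n$. Put $A_n=I-\mathbb E-S_n$. Then $\|A_n\|\le2$, and $e^{-tA_n}$ is contractive on $L^p$ for $t\ge0$. Since $S_n\mathbb E=\mathbb ES_n=0$,
$$e^{-zA_n}=\mathbb E+e^{-z}e^{zS_n}(I-\mathbb E).$$
Fix $\delta<\pi/2$. For all but finitely many $n$ we have $\|S_n\|\le\frac12\cos\delta$, and every $S_n$ is nilpotent. So the second term decays exponentially on $\Sigma_\delta$, uniformly in $n$. Together with $\|A_n\|\le2$, this gives
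$$\sup_n\|e^{-zA_n}\|\le1+C_\delta\min(|z|,|z|^{-1}),\qquad z\in\Sigma_\delta.\tag{18}$$

Choose a sequence $(n_i)_{i\ge1}$ that takes every integer value $n\ge2$ infinitely often. On $L^p([0,1]^{\mathbb N})$, which is isometric to $L^p[0,1]$, define
$$U_z=\bigotimes_{i\ge1}\exp(-2^izA_{n_i}).$$
Since $A_n1=0$, this is well defined on the dense subspace of functions of finitely many coordinates. There it satisfies the semigroup law and is entire in $z$. By Fubini's theorem and (18),
$$\|U_z\|\le\prod_i\bigl(1+C_\delta\min(2^i|z|,2^{-i}|z|^{-1})\bigr)\le e^{4C_\delta},\qquad z\in\Sigma_\delta.$$
Also $\|U_t\|\le1$ for $t\ge0$. Thus $T_z=e^{-z}U_z$ is a bounded analytic $C_0$-semigroup of angle $\pi/2$, with $\|T_t\|\le e^{-t}$. Its negative generator $A$ is invertible, and $\omega(A)=0$. By Theorem A and (F1), $\omega_R(A)=\omega_H(A)\le\pi/2$.

**Failure of R-analyticity.** Suppose that $\omega_R(A)<\pi/2$. By (F2), the set $\{U_z:z\in\Sigma_\delta,\ |z|\le1\}$ is R-bounded for some $\delta>0$.

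Fix $z\in\Sigma_\delta$, an integer $n$, and $g$ in the span of the functions $h_k$ defining $S_n$. Write $g^{(i)}$ for $g$ as a function of the $i$-th coordinate. Let $F$ be a finite set of indices $i$ with $n_i=n$ and $2^{-i}|z|\le1$. For $i\in F$,
$$U_{2^{-i}z}\,g^{(i)}=(e^{-zA_n}g)^{(i)}.$$
R-boundedness and Khintchine's inequality give
$$\Bigl\|\Bigl(\frac1{|F|}\sum_{i\in F}|(e^{-zA_n}g)^{(i)}|^2\Bigr)^{1/2}\Bigr\|_p\le C\,\Bigl\|\Bigl(\frac1{|F|}\sum_{i\in F}|g^{(i)}|^2\Bigr)^{1/2}\Bigr\|_p,$$
with $C$ independent of $z,n,g,F$. Let $|F|\to\infty$. The functions are bounded, so the law of large numbers yields
$$\|e^{-zA_n}g\|_2\le C\|g\|_2.$$

Let $V$ be the backward shift on $\ell^2$. In the orthonormal basis $(h_k)_{k\le n}$, the operator $A_n$ acts as the restriction of $I-(1+1/n)^{-2}V$ to the first $n$ coordinates. Letting $n\to\infty$, we get
$$\|e^{-z(I-V)}\|_{\ell^2\to\ell^2}\le C,\qquad z\in\Sigma_\delta.$$
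Every $\zeta$ with $|\zeta|<1$ is an eigenvalue of $V$. Hence $\operatorname{Re}\,z(1-\zeta)\ge0$ for all such $\zeta$ and all $z\in\Sigma_\delta$. This is impossible, because $\arg(1-\zeta)$ comes arbitrarily close to $\pi/2$.

Therefore $\omega_R(A)=\omega_H(A)=\pi/2$, and maximal regularity fails by (F2). $\blacksquare$

## References

- [AFL] C. Arhancet, S. Fackler, C. Le Merdy, *Isometric dilations and $H^\infty$ calculus for bounded analytic semigroups and Ritt operators*, Trans. Amer. Math. Soc. 369 (2017).
- [Ar] C. Arhancet, *Dilations of semigroups on von Neumann algebras and noncommutative $L^p$-spaces*, arXiv:1603.04901.
- [AS] M. Akcoglu, L. Sucheston, *Dilations of positive contractions on $L_p$ spaces*, Canad. Math. Bull. 20 (1977).
- [BBL] R. Bañuelos, K. Bogdan, T. Luks, *Hardy–Stein identities and square functions for semigroups*, J. London Math. Soc. 94 (2016).
- [CD] A. Carbonaro, O. Dragičević, *Functional calculus for generators of symmetric contraction semigroups*, Duke Math. J. 166 (2017).
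- [CLR] C. Coine, M. Laforge, É. Ricard, *Schur tests and estimates for positive semigroups on non commutative $L_p$*, arXiv:2609.09339.
- [Co] M. Cowling, *Harmonic analysis on semigroups*, Ann. of Math. 117 (1983).
- [Fa] S. Fackler, *Regularity properties of sectorial operators: counterexamples and open problems*, arXiv:1407.1142.
- [Fe] G. Fendler, *Dilations of one parameter semigroups of positive contractions on $L^p$ spaces*, Canad. J. Math. 49 (1997).
- [FW] A. Fröhlich, L. Weis, *$H^\infty$ calculus and dilations*, Bull. Soc. Math. France 134 (2006).
- [HJX] U. Haagerup, M. Junge, Q. Xu, *A reduction method for noncommutative $L_p$-spaces and applications*, Trans. Amer. Math. Soc. 362 (2010).
- [HNVW] T. Hytönen, J. van Neerven, M. Veraar, L. Weis, *Analysis in Banach Spaces*, Vol. II, Springer, 2017.
- [HP] M. Hieber, J. Prüss, *Functional calculi for linear operators in vector-valued $L^p$-spaces via the transference principle*, Adv. Differential Equations 3 (1998).
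- [JL] M. Junge, C. Le Merdy, *Dilations and rigid factorisations on noncommutative $L^p$-spaces*, J. Funct. Anal. 249 (2007).
- [JLX] M. Junge, C. Le Merdy, Q. Xu, *$H^\infty$ functional calculus and square functions on noncommutative $L^p$-spaces*, Astérisque 305 (2006).
- [KLW] N. Kalton, E. Lorist, L. Weis, *Euclidean structures and operator theory in Banach spaces*, arXiv:1912.09347.
- [KW] N. Kalton, L. Weis, *The $H^\infty$-calculus and sums of closed operators*, Math. Ann. 321 (2001).
- [ME] *Akcoglu's maximal ergodic theorem on non-commutative $L_p$-spaces*, arXiv:2612.15450.
- [PX] G. Pisier, Q. Xu, *Non-commutative $L^p$-spaces*, Handbook of the Geometry of Banach Spaces, Vol. 2, 2003.
- [Ri] É. Ricard, *Hölder estimates for the noncommutative Mazur maps*, Arch. Math. 104 (2015).
- [We] L. Weis, *Operator-valued Fourier multiplier theorems and maximal $L_p$-regularity*, Math. Ann. 319 (2001).
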